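\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\def\dbar{\bar\partial}
\def\w{\wedge}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\Hk{{\mathcal H}}
\def\I{{\mathcal I}}
\def\J{{\mathcal J}}
\def\K{{\mathcal K}}
\def\M{{\mathcal M}}
\def\Ok{{\mathcal O}}
\def\Pk{{\mathcal P}}
\def\Q{{\mathcal Q}}
\def\Rk{{\mathcal R}}
\def\T{{\mathcal T}}
\def\W{{\mathcal W}}
\def\m{{\mathfrak m}}
\def\hot{\widehat\otimes}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\sHom{{\mathcal H}om}
\def\codim{\operatorname{codim}}
\def\supp{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ex}{Example}
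\numberwithin{equation}{section}

\title[The Dolbeault lemma on an analytic space]{The Dolbeault--Grothendieck lemma for smooth forms on an analytic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a locally irreducible analytic space, with a singular set of any dimension. We prove that the $\dbar$-equation with smooth data has local solutions that are smooth across the singularities, in degrees $1,\ldots,q$, if and only if the Poincar\'e lemma for holomorphic forms holds in these degrees. It follows that on a normal Stein space every smooth $\dbar$-closed $(0,1)$-form is $\dbar$ of a smooth function, and that on a normal space every closed smooth $(1,1)$-form has smooth local potentials. We also extend the Koszul--Malgrange integrability theorem to normal spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a reduced analytic space. A form on $X_{reg}$ is called smooth on $X$ if, near each point of $X$, it is induced by a smooth form in the ambient space of a local embedding. This defines sheaves $\E_X^{p,q}$. Starting from holomorphic ambient forms we get instead the sheaves $\Omega_X^p$ of K\"ahler differentials modulo torsion. If $X$ is a manifold, then the Dolbeault--Grothendieck lemma says that
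\begin{equation}\label{dolb}
0\to\Ok_X\to\E_X^{0,0}\stackrel{\dbar}{\longrightarrow}\E_X^{0,1}
\stackrel{\dbar}{\longrightarrow}\E_X^{0,2}\stackrel{\dbar}{\longrightarrow}\cdots
\end{equation}
is exact. For singular $X$, exactness at $\E_X^{0,0}$ is due to Malgrange and Spallek, \cite{Ma1}, \cite{Sp}. In higher degrees one can solve $\dbar\psi=\phi$ on the regular part. This was done by Henkin and Polyakov, \cite{HP}, for complete intersections, and by Andersson and Samuelsson, \cite{AS1}, for all spaces of pure dimension. In \cite{AS2} the latter authors enlarged $\E_X^{0,q}$ to sheaves of currents that do resolve $\Ok_X$. Other substitutes for \eqref{dolb} come from $L^2$-theory, see, e.g., \cite{PS}, \cite{Ru}, and \cite{Wa}.

These solutions may be singular along $X_{sing}$, and sometimes they have to be. It is pointed out in \cite{AS1} that the form $\bar w\,d\bar z$ has no smooth primitive on the curve $(z,w)=(t^3,t^7+t^8)$. One is thus led to ask for which spaces \eqref{dolb} itself is exact. In the example, the conjugate form $w\,dz$ has no holomorphic primitive. Our main result is that obstructions of this kind decide the matter.

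\begin{thm}\label{main}
Assume that $X$ is locally irreducible, and let $q\ge1$. The following are equivalent.

\smallskip\noindent
(i) For $1\le j\le q$, each $d$-closed germ in $\Omega_X^j$ belongs to $d\Omega_X^{j-1}$.

\smallskip\noindent
(ii) For $1\le j\le q$, each $\dbar$-closed germ in $\E_X^{0,j}$ belongs to $\dbar\E_X^{0,j-1}$.

\smallskip\noindent
(iii) For each coherent sheaf $\F$ on an open subset of $X$, the sequence
\begin{equation}\label{dolbF}
0\to\F\to\F\otimes_{\Ok_X}\E_X^{0,0}\stackrel{\dbar}{\longrightarrow}\cdots
\stackrel{\dbar}{\longrightarrow}\F\otimes_{\Ok_X}\E_X^{0,q+1}
\end{equation}
is exact.

\smallskip\noindent
(iv) For $1\le j\le q$, each $d$-closed germ of a smooth $j$-form on $X$ is $d$ of a smooth germ.
\end{thm}

With $\F=\Omega_X^p$, part (iii) is the Dolbeault lemma for $(p,j)$-forms, see Proposition~\ref{struct}. Since the sheaves of forms are fine, (iii) also shows that $H^j(X,\F)$, $j\le q$, is computed by global smooth forms.

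Condition (i) has been studied since Reiffen, \cite{Re}, and it is often easy to check. We say that $X$ is \emph{locally weighted homogeneous} if each of its germs is isomorphic to the germ at $0$ of a variety that is invariant under an action $z\mapsto(t^{a_1}z_1,\ldots,t^{a_n}z_n)$ with all $a_k>0$.

\begin{cor}\label{homog}
If $X$ is locally irreducible and locally weighted homogeneous, then \eqref{dolb} is exact in all degrees. This applies to quotient singularities, normal toric varieties, generic determinantal varieties, and Schubert varieties.
\end{cor}

In degree one, (i) holds on every normal space, and we get

\begin{thm}\label{normal}
Assume that $X$ is normal.

\smallskip\noindent
(i) If $X$ is Stein and $\phi$ is a smooth $\dbar$-closed $(0,1)$-form on $X$, then there is a smooth function $u$ on $X$ such that $\dbar u=\phi$.

\smallskip\noindent
(ii) Each $d$-closed smooth $(1,1)$-form on $X$ is locally $i\partial\dbar u$ for a smooth function $u$.
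\end{thm}

Part (i) fails for $(0,2)$-forms, see Example~\ref{e12}. In K\"ahler geometry on singular spaces the existence of local potentials is imposed as a separate condition, see, e.g., \cite{BG}. By (ii) it is automatic for closed smooth forms on a normal space.

There is also a non-linear version. For manifolds it is the theorem of Koszul and Malgrange, \cite{KM}.

\begin{thm}\label{integr}
Assume that $X$ is normal, and let $A$ be an $r\times r$ matrix of smooth $(0,1)$-forms on $X$ such that $\dbar A+A\w A=0$. Then near each point there is a smooth invertible matrix $g$ such that $\dbar g+Ag=0$.
\end{thm}

Thus a holomorphic vector bundle on a normal space is the same thing as a smooth bundle with a smooth integrable $\dbar$-operator.

In the first degree where the Dolbeault lemma fails, we can still decide for which forms the equation is solvable. Taylor series of forms on $X$ are defined in Section~\ref{smoothsec}.

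\begin{thm}\label{formal}
Let $X$ be locally irreducible. Assume that $q=0$, or that the conditions in Theorem~\ref{main} hold. Let $\phi$ be a smooth $\dbar$-closed $(0,q+1)$-form on $X$. Then $\dbar\psi=\phi$ has smooth local solutions if and only if it has a formal power series solution at each point. If in addition $X$ is Stein, then there is a global smooth solution.
\end{thm}

At an isolated singularity we can compute all the cohomology.

\begin{thm}\label{isol}
Let $x$ be an isolated singular point at which $X$ is irreducible, and let $j\ge1$. Then $h^j=\dim H^j(\Omega^\bullet_{X,x})$ is finite, and $H^j(\E^{0,\bullet}_{X,x})$ is a direct sum of $h^j$ copies of the completed local ring $\widehat\Ok_{X,x}$. If $X$ is a hypersurface, then \eqref{dolb} is exact near $x$ if and only if the germ $(X,x)$ is weighted homogeneous.
\end{thm}

The use of Taylor expansions to detect that a smooth form is not exact goes back to Bloom and Herrera, \cite{BH}. The complex \eqref{dolb} was also considered by Kantor, \cite{Kan}. We have not been able to consult that paper, and the isolated case may be known in part. To our knowledge the other results are new. When $X_{sing}$ has positive dimension the singularity may vary from point to point, with no vector fields along the strata, and the obstructions form a system of differential equations that need not be holonomic.

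Our method is to encode this system in a complex $\T$ of coherent $\D$-modules. Its holomorphic solutions measure the failure of the Poincar\'e lemma, and its smooth solutions measure the failure of the Dolbeault lemma. The first degree in which solutions occur turns out to depend only on the supports of the cohomology sheaves of $\T$. Several ideas are borrowed. The passage from differential complexes to $\D$-modules is that of \cite{MS}, the comparison of holomorphic and antiholomorphic systems is in the spirit of \cite{K2} and \cite{KS}, and conditions on codimensions of supports of the kind we use appear in \cite{K4}.

In Section~\ref{smoothsec} we describe smooth forms as a tensor product. This is the only place where local irreducibility is needed in Theorem~\ref{main}. Section~\ref{dsec} contains the general facts on $\D$-modules, and $\T$ is constructed in Section~\ref{tsec}. The remaining sections contain the proofs of the results above.

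\section{Smooth forms and their Taylor series}\label{smoothsec}

Let $X$ be a subvariety of a domain $U\subset\C^n$, with ideal sheaf $\J$. We write $\Ok$, $\A$, and $\E$ for the sheaves of holomorphic, real-analytic, and smooth complex-valued functions on $U$. A hat denotes completion with respect to the maximal ideal. Let $\K^p\subset\Omega^p$ be the sheaf of holomorphic $p$-forms whose pull-back to $X_{reg}$ vanishes. Then $\K^\bullet$ is a differential ideal of coherent sheaves, and $\Omega^p_X=\Omega^p/\K^p$.

We use two theorems of Malgrange, \cite[Ch.~VI]{Ma2}.

\smallskip\noindent
(M1) $\E_x$ is flat over $\A_x$.

\smallskip\noindent
(M2) A smooth section of $\E^r$ lies in the submodule generated by finitely many given sections of $\A^r$ if and only if, at each point, its Taylor series lies in the corresponding module of formal series.

\smallskip
For coherent $\Ok$-modules $\G$ and $\F$ we put
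$$
\E(\G,\F)=\G\otimes_{\Ok}\E\otimes_{\overline\Ok}\overline\F .
$$
A section of this sheaf has a Taylor series at $y$, which belongs to the completed tensor product $\widehat\G_y\hot\overline{\widehat\F_y}$ over $\C$. Notice that $\widehat\G_y$ is linearly compact, i.e., the dual of a discrete vector space. On such spaces $\hot$ is dual to the ordinary tensor product, so it is exact in each variable.

\begin{lma}\label{exact}
(i) The functor $\E(\G,\F)$ is exact in each variable.

\noindent
(ii) A section of $\E(\G,\F)$ vanishes if all its Taylor series vanish.
\end{lma}

\begin{proof}
The $\A$-module $\G\otimes\A\otimes\overline\F$ is finitely presented, and its completion at $y$ is $\widehat\G_y\hot\overline{\widehat\F_y}$. Since completion is faithfully flat, this module is exact in each variable, and (i) follows from (M1). Part (ii) is (M2).
\end{proof}

\begin{lma}\label{inject}
Assume that $X$ is irreducible at $x$. Let $\pi\colon\widetilde X\to X$ be a resolution of singularities and let $y\in\pi^{-1}(x)$. Then $\pi^*\colon\widehat\Omega^p_{X,x}\to\widehat\Omega^p_{\widetilde X,y}$ is injective.
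\end{lma}

\begin{proof}
Choose coordinates at $x$ so that $z'=(z_1,\ldots,z_d)$, $d=\dim_xX$, defines a finite map from $(X,x)$. Then $\pi^*dz_1\w\ldots\w\pi^*dz_d\not\equiv0$.

If $G\in\C[[z']]$ and $\pi^*G=0$, then the chain rule gives $\pi^*(\partial G/\partial z_k)=0$ for each $k$. By iteration all coefficients of $G$ vanish. The ring $\widehat\Ok_{X,x}$ is a domain, since $X$ is irreducible at $x$, and it is finite over $\C[[z']]$. Hence each of its non-zero ideals meets $\C[[z']]$ non-trivially. This proves the case $p=0$.

In general there is a non-zero $h\in\Ok_{X,x}$ such that $h\Omega^p_{X,x}$ is contained in the module spanned by the $dz'_I$, $|I|=p$. Assume that $\pi^*\alpha=0$ and write $h\alpha=\sum a_Idz'_I$. The forms $\pi^*dz'_I$ are linearly independent, so $\pi^*a_I=0$, and thus $h\alpha=0$. But multiplication by $h$ is injective on $\Omega^p_{X,x}$, and therefore on its completion.
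\end{proof}

\begin{prop}\label{struct}
If $X$ is locally irreducible, then the natural surjection $\E(\Omega_X^p,\Omega_X^q)\to\E_X^{p,q}$ is an isomorphism.
\end{prop}

\begin{proof}
Let $\phi$ be a section of the kernel. Then $\pi^*\phi=0$ on a resolution. If $x\in X$ and $y\in\pi^{-1}(x)$, the Taylor series of $\pi^*\phi$ at $y$ is the image of the Taylor series of $\phi$ at $x$ under $\pi^*\hot\overline{\pi^*}$. This map is injective by Lemma~\ref{inject}. Hence $\phi=0$ by Lemma~\ref{exact}~(ii).
\end{proof}

In particular, forms on $X$ have well-defined Taylor series. By a formal solution of $\dbar\psi=\phi$ at $x$ we mean a solution in $\widehat\Ok_{X,x}\hot\overline{\widehat\Omega^\bullet_{X,x}}$.

\begin{remark}
The proposition fails for $X=\{zw=0\}\subset\C^2$, since $z\bar w$ vanishes on $X$ but is not in the ideal $(zw,\bar z\bar w)$. We make no claim about \eqref{dolb} for spaces that are not locally irreducible.
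\end{remark}

Let $\D$ be the sheaf of holomorphic differential operators on $U$. If $N$ is a left $\D$-module, then the differential of the de~Rham complex $\Omega^\bullet\otimes_\Ok N$ descends to $\Omega_X^\bullet\otimes_\Ok N$. For a coherent $\Ok_X$-module $\F$ we put
$$
N_\F=\E(\Ok,\F).
$$
This is a $\D$-module, since $\D$ commutes with $\overline\Ok$, and it is flat over $\Ok$ by Lemma~\ref{exact}. By Proposition~\ref{struct}, the complex conjugate of $\F\otimes\E_X^{0,\bullet}$ is $\Omega_X^\bullet\otimes N_\F$. Moreover,
\begin{equation}\label{ambient}
0\to\overline\F\to\Omega^0\otimes N_\F\to\Omega^1\otimes N_\F\to\cdots
\end{equation}
is exact. Indeed, it is obtained by tensoring $\overline\F$ with $0\to\overline\Ok\to\E^{\bullet,0}\to0$, which is a bounded exact complex of flat $\overline\Ok$-modules.

\section{Solutions of $\D$-modules in flat modules}\label{dsec}

Let $\Pk$ be a bounded complex of $\D$-modules with coherent cohomology. If $N$ is a $\D_x$-module we write $\Ext^j(\Pk,N)$ for $\Ext^j_{\D_x}(\Pk_x,N)$. We say that $N$ is \emph{flat} if it is flat over $\Ok_x$. We need the following standard results; see \cite{K3} and \cite{HTT} for the first three.

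\smallskip\noindent
(D1) If $Z$ is a closed submanifold of codimension $c$, then the direct image is an equivalence from coherent $\D_Z$-modules to coherent $\D$-modules with support in $Z$. It takes $\Ok_Z$ to the algebraic local cohomology sheaf $\Hk^c_{[Z]}(\Ok)$.

\smallskip\noindent
(D2) If the characteristic variety of a coherent module $\Q$ is the whole cotangent bundle, then $\sHom_\D(\Q,\D)\neq0$.

\smallskip\noindent
(D3) (Cauchy--Kovalevskaya--Kashiwara.) If a smooth hypersurface $H$ is non-characteristic for $\Q$, then $\Q_H=\Ok_H\otimes_\Ok\Q$ is a coherent $\D_H$-module, and $\sHom_\D(\Q,\Ok)|_H=\sHom_{\D_H}(\Q_H,\Ok_H)$.

\smallskip\noindent
(D4) For $f\not\equiv0$ the $\D$-module $\Ok[1/f]$ is coherent, \cite{K1}. If $f(x)=0$, then $\Ext^j(\Ok[1/f],\Ok_x)=0$ for all $j$, \cite{Me}.

\begin{lma}\label{generic}
Let $\Q$ be a coherent $\D_Z$-module whose support is the whole manifold $Z$. Then $\Hom_{\D_{Z,x}}(\Q_x,\Ok_{Z,x})\ne0$ for some $x\in Z$.
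\end{lma}

\begin{proof}
We use induction over $\dim Z$, the case of a point being clear. We may assume that $Z$ is a ball and that $\Q$ has a good filtration.

If the characteristic variety is all of $T^*Z$, then (D2) gives a non-zero homomorphism $\Q_x\to\D_{Z,x}$ at some point. We compose it with evaluation on a function that is not annihilated by its image.

Otherwise we can shrink $Z$ and choose coordinates so that all the hyperplanes $z_1=\mathrm{const}$ are non-characteristic. Outside a countable union $\Sigma$ of proper analytic subsets, all graded pieces of the filtration are locally free. There $\Q_x$ is a free and non-zero $\Ok_{Z,x}$-module. Let $H$ be one of the hyperplanes, chosen through a point outside $\Sigma$. Then $H\setminus\Sigma$ is dense in $H$, so the support of $\Q_H$ is $H$. We conclude by (D3) and the induction hypothesis.
\end{proof}

The support of a coherent $\D$-module is analytic, and each local section is annihilated by a power of any function that vanishes on the support. Suppose that $f\in\Ok_x$ vanishes on the supports of all $\Hk^i(\Pk)$ and acts bijectively on $N$. Then
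\begin{equation}\label{ore}
\Ext^j(\Pk,N)=\Ext^j_{\D_x[1/f]}(\Pk_x[1/f],N)=0\quad\text{for all }j,
\end{equation}
since $\D_x[1/f]$ is flat over $\D_x$. We define
$$
\kappa(\Pk)=\min_i\big(\codim\supp\Hk^i(\Pk)-i\big),
$$
where the empty set has codimension $+\infty$.

\begin{prop}\label{first}
Let $\kappa=\kappa(\Pk)$.

\smallskip\noindent
(i) If $x\in U$ and $N$ is a flat $\D_x$-module, then $\Ext^j(\Pk,N)=0$ for $j<\kappa$.

\smallskip\noindent
(ii) If $\kappa<\infty$, then $\Ext^\kappa(\Pk,\Ok_x)\neq0$ for some $x\in U$.
\end{prop}

\begin{proof}
First let $\Pk$ be a single module whose support contains $x$ and has codimension $c$. Choose a regular sequence $f_1,\ldots,f_c$ in $\Ok_x$ that vanishes on the support. Put $N_0=N$ and $N_k=N_{k-1}[1/f_k]/N_{k-1}$. Since $N$ is flat, $f_k$ is injective on $N_{k-1}=\varinjlim_m N/(f_1^m,\ldots,f_{k-1}^m)N$. We thus have exact sequences of $\D_x$-modules
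$$
0\to N_{k-1}\to N_{k-1}[1/f_k]\to N_k\to0,
$$
and by \eqref{ore},
\begin{equation}\label{shift}
\Ext^j(\Pk,N)\simeq\Ext^{j-c}(\Pk,N_c).
\end{equation}
This vanishes for $j<c$. Now (i) follows by truncation, because
$$
\Ext^j(\Hk^i(\Pk)[-i],N)=\Ext^{j+i}(\Hk^i(\Pk),N).
$$

For (ii), choose $i$ and a component $Z$ of $\supp\Hk^i(\Pk)$ of codimension $c=\kappa+i$. For $i'>i$ the support of $\Hk^{i'}(\Pk)$ has codimension greater than $c$. Near a generic point of $Z$ we therefore have that $\Hk^{i'}(\Pk)=0$ for $i'>i$, and that the support of $\Hk^i(\Pk)$ is the manifold $Z$. The triangle $\tau_{<i}\Pk\to\Pk\to\Hk^i(\Pk)[-i]$ then gives the exact sequence
$$
\Ext^{\kappa-1}(\tau_{<i}\Pk,\Ok_x)\to\Ext^c(\Hk^i(\Pk),\Ok_x)\to\Ext^\kappa(\Pk,\Ok_x).
$$
The first term vanishes by (i). By \eqref{shift}, with coordinates that define $Z$ as the $f_k$, the middle term is $\Hom_{\D_x}(\Hk^i(\Pk)_x,\Hk^c_{[Z]}(\Ok)_x)$. By (D1) this equals $\Hom_{\D_{Z,x}}(\Q_x,\Ok_{Z,x})$, where $\Q$ is a coherent $\D_Z$-module with support $Z$. It is non-zero for some $x$ by Lemma~\ref{generic}.
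\end{proof}

\section{A complex of $\D$-modules associated to $X$}\label{tsec}

Let $x\in X$. We say that a flat $\D_x$-module $N$ is \emph{admissible} if

\smallskip\noindent
(a) the complex $\Omega_x^\bullet\otimes N$ has cohomology only in degree $0$, and

\smallskip\noindent
(b) $\Ext^j(\Ok[1/f],N)=0$ for all $j$ and all non-zero $f\in\J_x$.

\smallskip\noindent
We denote the cohomology in (a) by $N^\nabla$. The \emph{augmented complex} of $N$ is
\begin{equation}\label{aug}
0\to N^\nabla\to\Omega^0_{X,x}\otimes N\to\Omega^1_{X,x}\otimes N\to\cdots,
\end{equation}
with $N^\nabla$ placed in degree $-1$. For $N=\Ok_x$ this is the holomorphic de~Rham complex of $X$. For $N=N_{\F,x}$ it is the conjugate of \eqref{dolbF}.

\begin{lma}\label{adm}
The modules $\Ok_x$ and $N_{\F,x}$ are admissible for each coherent $\Ok_X$-module $\F$.
\end{lma}

\begin{proof}
For $\Ok_x$ this is the usual Poincar\'e lemma and (D4). For $N_{\F,x}$, condition (a) is \eqref{ambient}.

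To prove (b), fix $f$. Let $\I\subset\E$ be the sheaf of functions that vanish to infinite order on $\{f=0\}$, and let $\W=\E/\I$. We claim that
\begin{equation}\label{whit}
\Ext^j(\Ok[1/f],\W_x)=0\quad\text{for all } j.
\end{equation}

Since $\Ok[1/f]$ is coherent, it is enough to show that the global $\Ext$ groups of sheaves of $\D$-modules from $\Ok[1/f]$ to $\W$ vanish on each small open set $V$. Localizing the Spencer resolution of $\Ok$, we get a finite resolution of $\Ok[1/f]$ by finite sums of copies of $\D[1/f]$. So we may replace $\Ok[1/f]$ by $\D[1/f]=\bigcup_m\D f^{-m}$, which has a resolution
$$
0\to\D^{(\N)}\to\D^{(\N)}\to\D[1/f]\to0 .
$$
As $\W$ is fine, the groups in question are the kernel and the cokernel of
$$
\W(V)^\N\to\W(V)^\N,\qquad (u_m)\mapsto(u_m-fu_{m+1}).
$$

If $(u_m)$ is in the kernel, then each $u_m$ is divisible by all powers of $f$, so it is zero in $\W(V)$. Conversely, let smooth functions $v_m$ on $V$ be given. Take a cutoff function $\chi$ on $\C$ that is $1$ near the origin, and put
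$$
u_m=\sum_{k\ge0}\chi(f/\epsilon_{m,k})f^kv_{m+k}.
$$
On a compact set, the derivatives of order $\ell<k$ of the $k$th term are $O(\epsilon_{m,k}^{k-\ell})$. Hence the series converges in $C^\infty(V)$ if the $\epsilon_{m,k}$ are small enough. The Taylor series of $u_m-fu_{m+1}-v_m$ vanishes at each point of $\{f=0\}$. This proves \eqref{whit}.

Multiplication by $\bar f$ is $\D$-linear, and it is bijective on $\I$ by \L ojasiewicz' inequality. In view of \eqref{whit} it is therefore bijective on each $\Ext^j(\Ok[1/f],\E_x)$. Now $\F_x$ has a finite free resolution over $\Ok_x$. By Lemma~\ref{exact} and the five lemma, $\bar f$ is bijective on each $\Ext^j(\Ok[1/f],N_{\F,x})$ as well. On the other hand $\bar f$ annihilates $N_{\F,x}$, since $f\in\J_x$. Thus these groups vanish.
\end{proof}

We now shrink $U$ so that $\J$ is generated by functions $f_1,\ldots,f_r$. We may assume that $X\neq U$ and that no $f_k$ vanishes identically.

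\begin{prop}\label{defect}
There is a bounded complex $\T$ of $\D$-modules on $U$, with coherent cohomology supported in $X$, that has the following property. For $x\in X$ and flat $\D_x$-modules $N$ there are maps
\begin{equation}\label{natmap}
H^j(\Omega^\bullet_{X,x}\otimes N)\to\Ext^j(\T,N),
\end{equation}
natural in $N$. If $N$ is admissible, then $\Ext^j(\T,N)$ is isomorphic to the $j$th cohomology of \eqref{aug} for all $j$, and \eqref{natmap} is an isomorphism for $j\ge1$.
\end{prop}

\begin{proof}
Let $\M=\Omega_X^\bullet\otimes_\Ok\D$. This is a bounded complex of coherent right $\D$-modules with support in $X$. Its dual $\M^*=R\sHom_\D(\M,\D)$ is a bounded complex of left modules with coherent cohomology supported in $X$. For an $\Ok_x$-module $G$ we have $\operatorname{Tor}_k^{\D_x}(G\otimes\D_x,N)=\operatorname{Tor}_k^{\Ok_x}(G,N)$. Hence, if $N$ is flat,
\begin{equation}\label{solM}
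R\Hom_{\D_x}(\M_x^*,N)=\M_x\otimes^L_{\D_x}N=\Omega^\bullet_{X,x}\otimes N .
\end{equation}
The dual of $\Omega^\bullet\otimes\D$ is the Spencer resolution of $\Ok$. The restriction map $\Omega^\bullet\to\Omega_X^\bullet$ therefore gives a morphism $\M^*\to\Ok$ in the derived category.

Let $\Rk$ be the \v Cech complex
$$
\Ok\to\bigoplus_k\Ok[1/f_k]\to\bigoplus_{k<\ell}\Ok[1/f_kf_\ell]\to\cdots,
$$
with $\Ok$ in degree $0$. It is exact outside $X$, and its terms are coherent by (D4). The kernel of the projection $\Rk\to\Ok$ has as terms finite sums of modules $\Ok[1/f]$, where $f$ vanishes on $X$. By \eqref{ore} we have $R\sHom_\D(\M^*,\Ok[1/f])=0$ for such $f$. Thus $\M^*\to\Ok$ factors through $\Rk$. We define $\T$ by a distinguished triangle
$$
\T\to\M^*\to\Rk\to\T[1],
$$
and \eqref{natmap} by means of \eqref{solM} and the first arrow.

If $N$ is admissible, then by (b) and (a),
$$
R\Hom_{\D_x}(\Rk_x,N)\simeq R\Hom_{\D_x}(\Ok_x,N)=\Omega_x^\bullet\otimes N\simeq N^\nabla .
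$$
The map from this complex to \eqref{solM} is induced by restriction of forms. Hence $R\Hom_{\D_x}(\T_x,N)$ is the cone of $N^\nabla\to\Omega^\bullet_{X,x}\otimes N$, which is \eqref{aug}.
\end{proof}

From now on $\kappa=\kappa(\T)$.

\begin{cor}\label{kappa}
(i) The number $\kappa$ is the least $j\ge1$ such that $H^j(\Omega^\bullet_{X,x})\ne0$ for some $x\in X$. It is $+\infty$ if there is no such $j$.

\smallskip\noindent
(ii) If $N$ is admissible, then \eqref{aug} is exact in degrees less than $\kappa$.

\smallskip\noindent
(iii) Let $N\subset N'$ be $\D_x$-modules such that $N$ is admissible and $N'/N$ is flat. Then $H^j(\Omega^\bullet_{X,x}\otimes N)\to H^j(\Omega^\bullet_{X,x}\otimes N')$ is injective for $1\le j\le\kappa$.
\end{cor}

\begin{proof}
The augmented complex of $\Ok_x$ is exact in degrees $\le0$, since a holomorphic germ whose differential vanishes on $X_{reg}$ is constant. Thus (i) and (ii) follow from Propositions~\ref{first} and \ref{defect}.

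In (iii) the module $N'$ is flat, and $\Ext^{j-1}(\T,N'/N)=0$ by Proposition~\ref{first}. So $\Ext^j(\T,N)\to\Ext^j(\T,N')$ is injective, and we conclude by the naturality of \eqref{natmap}.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{normal}, and \ref{formal}}\label{pfsec}

In this section $X$ is locally irreducible. We first record a consequence of Corollary~\ref{kappa}.

\begin{lma}\label{holprim}
Let $1\le j\le\kappa$, and let $\gamma\in\Omega^j_{X,x}$ be $d$-closed. If $\gamma=\partial v$ for some $v\in\E_{X,x}^{j-1,0}$, then $\gamma\in d\Omega^{j-1}_{X,x}$.
\end{lma}

\begin{proof}
The Taylor series of $v$ lies in $\widehat\Omega^{j-1}_{X,x}\hot\overline{\widehat\Ok_{X,x}}$. Reducing modulo the maximal ideal of the second factor we get a primitive of $\gamma$ in $\widehat\Omega^{j-1}_{X,x}$. Since $\widehat\Ok_x$ is faithfully flat over $\Ok_x$, the quotient $\widehat\Ok_x/\Ok_x$ is flat. Now apply Corollary~\ref{kappa}~(iii) to $\Ok_x\subset\widehat\Ok_x$.
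\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
All the statements are local, so we may assume that we are in the situation of Section~\ref{tsec}. By Corollary~\ref{kappa}~(i), condition (i) means that $\kappa>q$. In that case (iii) follows from Lemma~\ref{adm} and Corollary~\ref{kappa}~(ii), and clearly (iii) implies (ii).

Suppose that (i) fails, so that $\kappa\le q$. Take a closed germ $\gamma\in\Omega^\kappa_{X,x}$ that has no holomorphic primitive. By Lemma~\ref{holprim} it is not $\partial$ of a smooth form. Thus the smooth $\dbar$-closed $(0,\kappa)$-form $\bar\gamma$ is not $\dbar$-exact, and (ii) fails. If we had $\gamma=dv$ with $v$ smooth, then $\gamma$ would be $\partial$ of the $(\kappa-1,0)$-component of $v$. So (iv) fails too.

Finally assume (i), and hence (iii). Let $\phi$ be a closed germ of a smooth $j$-form, $1\le j\le q$. Its component of lowest holomorphic degree $p$ is $\dbar$-closed. If $p<j$, this component is $\dbar$-exact by (iii) with $\F=\Omega_X^p$, so we can raise $p$ by subtracting an exact form. We end up with a closed $(j,0)$-form. It belongs to $\Omega_X^j$ by (iii), and so it is exact by (i). This proves (iv).
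\end{proof}

\begin{proof}[Proof of Corollary~\ref{homog}]
Let $\rho_t$ be the action and $\xi=\sum a_kz_k\,\partial/\partial z_k$ its generator. On ambient holomorphic forms of positive degree, the operator
$$
h\alpha=\int_0^1\xi\lrcorner\rho_t^*\alpha\,\frac{dt}{t}
$$
satisfies $dh\alpha+hd\alpha=\alpha$. It maps $\K^\bullet$ into itself, because $\rho_t$ preserves $X_{reg}$ and $\xi$ is tangent to $X_{reg}$. Hence condition (i) in Theorem~\ref{main} holds for all $q$, cf.\ \cite{Re}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{normal}]
We first verify condition (i) in Theorem~\ref{main} for $q=1$. Let $\alpha\in\Omega^1_{X,x}$ be closed, let $\pi\colon\widetilde X\to X$ be a resolution, and put $F=\pi^{-1}(x)$. For $y\in F$ let $h_y$ be the germ of the primitive of $\pi^*\alpha$ that vanishes at $y$. Since $\alpha$ is induced by an ambient form and $\pi$ is constant on $F$, the function $h_y$ vanishes on $F$ near $y$. Thus the germs $h_y$ patch to a holomorphic function in a neighborhood of $F$. As $\pi$ is proper and $X$ is normal, this function descends to a primitive of $\alpha$ in $\Ok_{X,x}$.

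It follows that \eqref{dolb} is exact at $\E^{0,0}_X$ and $\E_X^{0,1}$. If $X$ is Stein, then $H^1(X,\Ok_X)=0$, and we get part (i).

For (ii), let $\omega$ be a closed smooth $(1,1)$-form near $x$. By Theorem~\ref{main} with $\F=\Omega^1_X$ we have $\omega=\dbar v$ for a smooth $(1,0)$-form $v$. Then $\gamma=\partial v$ is $\dbar$-closed, so it is a closed germ in $\Omega_X^2$. Since $\kappa\ge2$, Lemma~\ref{holprim} gives $\beta\in\Omega^1_{X,x}$ such that $d\beta=\gamma$. Now $v-\beta$ is a $\partial$-closed smooth $(1,0)$-form. By the conjugate of the Dolbeault lemma in degree one, $v-\beta=-i\partial u$ for a smooth function $u$. Thus $\omega=\dbar(v-\beta)=i\partial\dbar u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{formal}]
A smooth solution gives formal ones by Taylor expansion. For the converse we fix $x\in X$ and put
$$
N=N_{\Ok_X,x},\qquad
N'=\varinjlim_{V\ni x}\ \prod_{y\in V}\widehat\Ok_y\hot\overline{\widehat\Ok_{X,y}} .
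$$
Taylor expansion defines a map of $\D_x$-modules $N\to N'$. If $\G$ is a coherent sheaf near $x$, then a finite presentation of $\G$ shows that
$$
\G_x\otimes N'=\varinjlim_{V\ni x}\ \prod_{y\in V}\widehat\G_y\hot\overline{\widehat\Ok_{X,y}} .
$$
This is exact in $\G$, so $N'$ is flat. By Lemma~\ref{exact}~(ii) the map $\G_x\otimes N\to\G_x\otimes N'$ is injective for each $\G$. Hence $N\subset N'$, and $N'/N$ is flat.

By hypothesis $\bar\phi$ is exact in $\Omega^\bullet_{X,x}\otimes N'$, and $q+1\le\kappa$. By Corollary~\ref{kappa}~(iii) it is exact in $\Omega^\bullet_{X,x}\otimes N$, which means that there is a smooth solution near $x$.

Since \eqref{dolb} is exact in degrees $\le q$, the obstruction to patching the local solutions lies in $H^{q+1}(X,\Ok_X)$. This group vanishes if $X$ is Stein.
\end{proof}

\section{Integrable connections}\label{intsec}

To prove Theorem~\ref{integr} we solve the equation formally, then on a resolution, and finally we show that the solution descends. We use two known results. The first one is Grauert's theorem on formal functions, see \cite{BS}. If $\pi\colon\widetilde X\to X$ is proper and $\G$ is coherent, it says that
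\begin{equation}\label{ff}
\widehat{(\pi_*\G)}_x=\varprojlim_m H^0(\pi^{-1}(x),\G/\m_x^m\G).
\end{equation}
If $\pi$ is a resolution of a normal space and $\G=\Ok_{\widetilde X}$, the left-hand side is $\widehat\Ok_{X,x}$.

The second one is the composite function theorem of Bierstone and Milman, \cite{BM}. Let $\pi$ be a proper real-analytic map from a manifold to an open set $V$ in Euclidean space, with semianalytic image, and let $u$ be a smooth function on the source. Assume that for each $x$ in the image there is a formal series at $x$ whose pull-back is the Taylor series of $u$ at every point of $\pi^{-1}(x)$. Then $u=\pi^*v$ for some $v\in C^\infty(V)$.

\begin{lma}\label{formalflat}
Let $X$ be normal and let $B$ be a finite-dimensional associative $\C$-algebra with unit. If $a\in B\otimes\widehat\Omega^1_{X,x}$ and $da+a\w a=0$, then there is a unique $h\in B\otimes\widehat\Ok_{X,x}$ such that $dh+ah=0$ and $h(x)=1$.
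\end{lma}

\begin{proof}
Choose a resolution $\sigma\colon X'\to X$ such that $F=\sigma^{-1}(x)$ is a divisor with normal crossings, and let $\I_F$ be its reduced ideal. Then $\sigma^*a$ is a $1$-form with coefficients in $B\otimes\varprojlim\Ok_{X'}/\I_F^m$. At each $y\in F$ the formal Frobenius theorem gives a unique power series $h_y$ such that $dh_y+(\sigma^*a)h_y=0$ and $h_y(y)=1$. We claim that the $h_y$ are the Taylor series of one section of $B\otimes\varprojlim\Ok_{X'}/\I_F^m$.

Take a coordinate polydisc $\Delta$ centered at $y$ in which $F$ is a union of coordinate hyperplanes, and let $\xi=\sum w_k\,\partial/\partial w_k$. The series $h_y$ solves the radial equation
\begin{equation}\label{radial}
\xi h+bh=0,\qquad h(0)=1,
\end{equation}
where $b=\xi\lrcorner\sigma^*a$. Since $b(0)=0$, this equation determines the homogeneous terms of $h$ recursively. In particular, the class of $h$ modulo a monomial ideal only depends on the class of $b$.

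Modulo $\I_F^m$ we can replace $b$ by a holomorphic function in $\Delta$, by truncating the series $a$. Then \eqref{radial} is a linear differential equation along each ray, and its solution is holomorphic in $\Delta$. These solutions define a section $h$ of $B\otimes\varprojlim\Ok_{X'}/\I_F^m$ over $\Delta$ whose Taylor series at $y$ is $h_y$.

Membership in a monomial ideal can be read off from the Taylor series at the center. Therefore $dh+(\sigma^*a)h=0$ in all of $\Delta$. Moreover, $b=0$ on $F$, since $\xi$ is tangent to $F$ and $\sigma$ is constant there. Thus $h=1$ on $F\cap\Delta$. It follows that the Taylor series of $h$ at any $y'\in F\cap\Delta$ is $h_{y'}$, and the claim is proved.

By \eqref{ff} the section comes from an element $h\in B\otimes\widehat\Ok_{X,x}$. The equation for $h$, as well as the uniqueness, follows from Lemma~\ref{inject}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{integr}]
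Let $x\in X$. We apply the lemma to the Taylor series of $\bar A$ at $x$, with $B$ the algebra of $r\times r$ matrices over the conjugate of $\Ok_{X,x}/\m_x^\ell$. By uniqueness we can pass to the limit in $\ell$. After conjugation we get an invertible formal solution $\hat g_x$ of $\dbar g+Ag=0$. By Borel's theorem there is a smooth matrix $g_x$ near $x$ with Taylor series $\hat g_x$.

Let $\pi\colon\widetilde X\to X$ be a resolution. By \cite{KM}, the operator $\dbar+\pi^*A$ turns the trivial smooth bundle of rank $r$ on $\widetilde X$ into a holomorphic bundle. Let $\G$ be its sheaf of holomorphic sections.

If $s$ is a column of $\pi^*g_x$, then $(\dbar+\pi^*A)s$ vanishes to infinite order on $\pi^{-1}(x)$. By (M2) it vanishes modulo $\m_x^m$ for each $m$. As in \eqref{ambient}, the kernel of $\dbar$ on $(\G/\m_x^m\G)\otimes\E_{\widetilde X}$ is $\G/\m_x^m\G$. Hence the columns of $\pi^*g_x$ define a frame for $\varprojlim\G/\m_x^m\G$ along $\pi^{-1}(x)$, and this frame has the same Taylor series as $\pi^*g_x$.

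Now fix $x_0\in X$. By \eqref{ff} there are holomorphic sections of $\G$ near $\pi^{-1}(x_0)$ that agree with the columns of $\pi^*g_{x_0}$ modulo $\m_{x_0}$. They form a frame $\tilde g$ over $\pi^{-1}(V)$ for a neighborhood $V$ of $x_0$.

For $x\in V$, the two formal frames $\pi^*g_x$ and $\tilde g$ along $\pi^{-1}(x)$ differ by an invertible matrix $k_x$. By \eqref{ff} and normality, its entries belong to $\widehat\Ok_{X,x}$. Thus the Taylor series of $\tilde g$ at every point of $\pi^{-1}(x)$ is the pull-back of the single series $\hat g_xk_x^{-1}$. By the composite function theorem, $\tilde g=\pi^*g$ for a smooth matrix $g$ on $V$. It is invertible and satisfies $\dbar g+Ag=0$, since $\tilde g$ is a holomorphic frame.
\end{proof}

\section{Isolated singularities}\label{isolsec}

\begin{proof}[Proof of Theorem~\ref{isol}]
The Poincar\'e lemma holds on $X_{reg}$. By Corollary~\ref{kappa}~(i), applied outside $x$, we may thus assume that the cohomology of $\T$ is supported at $x$. By (D1), $\Hk^{n-j}(\T)$ is a direct sum of a finite number $m_j$ of copies of $\B=\D/\D\m_x$.

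If $N$ is flat, the Koszul complex shows that $\Ext^k(\B,N)=\Ext^k_{\Ok_x}(\C,N)$ is $N/\m_xN$ for $k=n$ and zero otherwise. Therefore
$$
\Ext^j(\T,N)\simeq(N/\m_xN)^{m_j}.
$$
Taking $N=\Ok_x$ we find that $h^j=m_j$ for $j\ge1$. For $N=N_{\Ok_X,x}$, Lemma~\ref{exact}~(ii) and Borel's theorem give
$$
N/\m_xN=\E(\Ok/\m_x,\Ok_X)_x=\overline{\widehat\Ok_{X,x}}.
$$
The first statement now follows from Proposition~\ref{defect} by conjugation.

Let $X=\{f=0\}$ be a reduced hypersurface of dimension $d$, with Milnor number $\mu$ and Tjurina number $\tau$ at $x$. The map $\alpha\mapsto df\w\alpha$ embeds $\Omega^d_{X,x}$ in $\Omega_x^{d+1}/f\Omega_x^{d+1}$. It follows that
$$
H^d(\Omega^\bullet_{X,x})\simeq
\frac{df\w\Omega_x^d+f\Omega_x^{d+1}}{df\w d\Omega_x^{d-1}+f\Omega_x^{d+1}} .
$$
The numerator has codimension $\tau$ in $\Omega_x^{d+1}$. The denominator has codimension $\mu$, because $\Omega_x^{d+1}/df\w d\Omega_x^{d-1}$ is a free $\C\{f\}$-module of rank $\mu$, \cite{Br}, \cite{Se}. Thus $h^d=\mu-\tau$.

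If \eqref{dolb} is exact, then $\mu=\tau$, and the germ is weighted homogeneous by Saito's theorem, \cite{Sa}. The converse follows from Corollary~\ref{homog}.
\end{proof}

\begin{ex}
The curve $t\mapsto(t^3,t^7+t^8)$ from the introduction has $\mu=12$ and $\tau=11$. Hence $h^1=1$, and the obstructions to smooth solvability at the origin form one copy of $\widehat\Ok_{X,0}$. On the curve $t\mapsto(t^3,t^7)$, which is topologically the same, every smooth $(0,1)$-form has a smooth primitive.
\end{ex}

\begin{ex}\label{e12}
The surface $z_1^2+z_2^3+z_3^7+z_2z_3^5=0$ is normal near the origin, and again $\mu-\tau=1$. By Theorem~\ref{normal} each smooth $\dbar$-closed $(0,1)$-form has a smooth primitive there. By Theorem~\ref{isol} the germs of smooth $(0,2)$-forms modulo the exact ones form an infinite-dimensional space. Theorem~\ref{formal} says that the exact ones are recognized by their Taylor series at the origin.
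\end{ex}

\end{document}
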